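# Quantum invariants of graph manifolds: asymptotic expansions for every gauge group, and counterexamples to the asymptotic expansion conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every compact, simple, simply connected group $G$ and every closed oriented graph manifold, we prove that the Reshetikhin–Turaev invariants have a complete asymptotic expansion in $r^{-1/2}$ and $\log r$. Its phases are Chern–Simons invariants of flat $G$-connections. There are no logarithms for Seifert manifolds whose base is orientable or non-orientable of even genus, which proves the asymptotic expansion conjecture for them. In general logarithms do occur, and the conjecture is false for every $G$. For $SU(2)$ it already fails for the flat Hantzsche–Wendt manifold.

## 1. Introduction

Let $G$ be compact, simple and simply connected, of rank $l$. Let $\tau_r(M)$ be the Reshetikhin–Turaev invariant of a closed oriented 3-manifold $M$ at shifted level $r\ge h^\vee$, normalized by $\tau_r(S^1\times S^2)=1$. Let $CS_G(M)\subset\mathbb R/\mathbb Z$ be the finite set of Chern–Simons invariants of flat $G$-connections. Put $\mathbf e(x)=e^{2\pi ix}$.

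The *asymptotic expansion conjecture* (AEC), formulated by Andersen following Witten, says that
$$\tau_r(M)\sim\sum_{\theta\in CS_G(M)}\mathbf e(r\theta)\,W_\theta(r)\qquad(r\to\infty),\tag{1}$$
where each $W_\theta$ is a Puiseux series in $1/r$. This is the form stated for $SU(2)$ in [AHLMSS]. The earlier forms in [A1, HT1, H2] imply it.

### Previous results

For general $G$, Hansen and Takata [HT1, HT2] computed $\tau_r$ for all Seifert manifolds. They obtained the expansion for lens spaces, leaving the identification of the phases as a conjecture. Jeffrey [J] treated certain torus bundles. Andersen [A2] treated finite order mapping tori, using the gauge-theoretic definition of the invariants.

For $G=SU(2)$, more is known about graph manifolds.

* Hansen [H2], building on Rozansky [R], proved the AEC for Seifert manifolds whose base is orientable of positive genus, or non-orientable of even genus, or $S^2$ with at most three exceptional fibres. With more fibres over $S^2$ he found extra terms and conjectured that they vanish. Non-orientable bases of odd genus were left open, apart from $\mathbb{RP}^2$ with at most one exceptional fibre. See also [C], and [AJ] for torus bundles.
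* Andersen, Han, Li, Mistegård, Sauzin and Sun [AHLMSS] proved the AEC for Seifert integral homology spheres.
* Murakami [M] obtained an expansion for negative definite plumbed manifolds, without identifying the phases with Chern–Simons invariants.

Andersen and Petersen [AP] allow logarithms in their expansions for certain mapping tori containing a coloured link. I know of no earlier example in which a logarithm is shown to occur.

### New results

Let $\mathcal E$ be the ring of functions that have an asymptotic expansion
$$J(r)\sim\sum_{j\in\mathbb Z,\ j\le j_0}r^{j/2}P_j(\log r),$$
where the $P_j$ are polynomials of bounded degree. Let $\mathcal E_0$ be the subring in which all $P_j$ are constant.

**Theorem A.** For every $G$ and every closed connected oriented graph manifold $M$,
$$\tau_r(M)=\sum_{\theta\in CS_G(M)}\mathbf e(r\theta)\,W_\theta(r)\qquad\text{with } W_\theta\in\mathcal E .$$

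**Theorem B.** For every $G$ we have $W_\theta\in\mathcal E_0$, and so the AEC holds, in the following cases:

1. $M$ is a Seifert manifold whose base is orientable, or non-orientable of even genus;
2. $M$ is plumbed along a tree, with arbitrary genera and definite intersection matrix.

Part 1 extends the lens space theorem of [HT1] and settles Hansen's vanishing conjecture. Part 2 shows that the phases which actually occur in Murakami's expansion are $SU(2)$ Chern–Simons invariants. The next theorem shows that odd genus cannot be included in Theorem B, and that the logarithms in Theorem A are needed for every $G$.

**Theorem C.**

1. Let $G=SU(2)$. Let $M_{HW}$ be the Hantzsche–Wendt manifold, the Seifert manifold over $\mathbb{RP}^2$ with non-normalized invariants $(2,1),(2,-1)$. Then
$$\tau_r(M_{HW})=(-1)^r\sqrt{\frac2r}\sum_{\substack{0<n<r\\ n\text{ odd}}}\cot\frac{\pi n}{2r}=(-1)^r\,\frac{\sqrt{2r}}{\pi}\log r+O(\sqrt r).$$
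2. Let $M_0$ be obtained from two copies of (one-holed torus)$\times S^1$ by a gluing that exchanges the two circle factors of the boundary. For every $G$ there are $c,C>0$ such that, for large $r$,
$$c\log r\le r^{-l-\frac12\dim G}\,\tau_r(M_0)\le C(\log r)^l .$$

Neither sequence has an expansion of the form (1), for any finite set of real phases.

The introductions of [HT2, H2] report an announced proof of the AEC for $SU(n)$ and all $M$. By Theorem C, such a statement cannot hold without logarithms.

A nonzero finite sum $\sum c_\theta\mathbf e(r\theta)$ has positive mean square over the integers. Hence the expansions in Theorem A are unique.

The use of Poisson summation in this subject goes back to [J, R]. Localization in phase space is inspired by Charles and Marché [CM]. The character formula in Lemma 3 is the one used by Witten [W] and Liu [L] for volumes of moduli spaces. Lemma 4 is in the spirit of [KK, Au].

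## 2. Conventions and the plumbing formula

Let $T\subset G$ be a maximal torus with Lie algebra $\mathfrak t$, and let $\Lambda=\ker(\exp|_{\mathfrak t})$ be the coroot lattice. Normalize the invariant inner product so that short coroots have squared length 2. Then $\Lambda$ is even, and its dual $\Lambda^*$ is the weight lattice.

We regard the roots as a subset $R\subset\mathfrak t$, with $\exp x$ acting on the root space of $\alpha$ by $\mathbf e(\langle\alpha,x\rangle)$. Each coroot $\alpha^\vee$ is an integer multiple of $\alpha$. Let $W$ be the Weyl group, $\varepsilon$ its sign character, and $\rho$ the Weyl vector.

Call $x\in\mathfrak t$ *regular* if no $\langle\alpha,x\rangle$ is an integer. The group $W_{\rm aff}=W\ltimes\Lambda$ acts freely on the regular points, with the open alcove $\mathfrak A$ as fundamental domain. Put
$$\Delta(x)=\prod_{\alpha>0}2\sin\pi\langle\alpha,x\rangle .$$

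The colours are $I_r=\Lambda^*\cap r\mathfrak A$, where the colour $\lambda$ has highest weight $\lambda-\rho$. The twists and the anomaly are [BK, §3.3]
$$\mathsf t_\lambda=\mathbf e\Big(\frac{|\lambda|^2-|\rho|^2}{2r}\Big),\qquad \kappa_r=\mathbf e\Big(-\frac{(r-h^\vee)\dim G}{8r}\Big).$$
Put
$$S^\pm_{\lambda\mu}=\frac{(\mp i)^{|R^+|}}{|\Lambda^*/r\Lambda|^{1/2}}\sum_{w\in W}\varepsilon(w)\,\mathbf e\Big(\pm\frac{\langle\lambda,w\mu\rangle}r\Big),$$
and $S=S^+$, $D=S_{\rho\rho}^{-1}$. The quantum dimensions are $d_\lambda=DS_{\rho\lambda}=\Delta(\lambda/r)/\Delta(\rho/r)$. The Hopf link with linking number $\pm1$ has invariant $DS^\pm_{\lambda\mu}$.

If a connection on $M=\partial X$ extends over $X$ with curvature $F$, its Chern–Simons invariant is $-\frac12\int_X\langle F\wedge F\rangle$ mod $\mathbb Z$. For $SU(n)$ this is $\frac1{8\pi^2}\int_X\operatorname{tr}(F\wedge F)$.

### Plumbing

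Let $\Gamma=(V,E)$ be a finite connected graph without loops. Multiple edges are allowed. Each vertex has a genus $g_v\ge0$ and an integer $b_v$, and each edge has a sign $s_e=\pm1$. Put
$$m_v=2g_v-2+\deg v .$$
Let $X_v$ be the disc bundle of Euler number $b_v$ over the closed oriented surface $\Sigma_v$ of genus $g_v$. Plumbing these bundles gives a 4-manifold $X_\Gamma$ with intersection matrix $B$ and boundary $M_\Gamma$.

Every closed connected oriented graph manifold is some $M_\Gamma$. The moves of Neumann's calculus [N] remove loops and non-orientable bases, and they realize connected sums by connected graphs.

We use the standard formula
$$\tau_r(M_\Gamma)=\kappa_r^{\operatorname{sign}B}\sum_{\lambda\in I_r^V}\ \prod_v S_{\rho\lambda_v}^{-m_v}\,\mathsf t_{\lambda_v}^{b_v}\prod_{e=uv}S^{s_e}_{\lambda_u\lambda_v}.\tag{2}$$
It follows from the definition of $\tau_r$ [T, §II.2] applied to the Kirby diagram of $X_\Gamma$ [GS, §6.1]. Indeed, a 0-framed surgery circle around two antiparallel strands of colour $\lambda$ cuts and reconnects them, with a factor $D^2/d_\lambda$. So a vertex contributes $d_{\lambda}^2\mathsf t_\lambda^{b_v}(D^4d_\lambda^{-2})^{g_v}$, an edge contributes $DS^{s_e}_{\lambda\mu}/(d_\lambda d_\mu)$, and each independent cycle contributes $D^2$. Multiplying by the normalization $\kappa_r^{\operatorname{sign}B}D^{-1-|V|-2\sum g_v-b_1(\Gamma)}$ gives (2).

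We also use Hansen's formula ([H1, Theorem 4.1], restated as [HT1, Theorem 3.1]) in the following form.

**(H)** For a Seifert manifold with non-orientable base of genus $g$, the invariant is given by (2) for the usual star-shaped graph with centre $v_0$, with these changes. One has $m_{v_0}=g-2+\deg v_0$. The colour $\lambda_{v_0}$ is self-dual and is weighted by the $g$-th power of its Frobenius–Schur sign. The exponent of $\kappa_r$ is an integer independent of $r$.

### Unfolding

Let $H$ be the set of half-edges, and call the two halves of an edge $e^-$ and $e^+$. For $x\in\mathfrak t^V$ and a half-edge $h$ at $v$, write $x_h=x_v$. For $w\in W^E$ put
$$Q_w(x)=\tfrac12\sum_vb_v|x_v|^2+\sum_es_e\langle x_{e^-},w_ex_{e^+}\rangle,$$
and define
$$F_r(x)=\prod_v\Delta(x_v)^{-m_v}\sum_{w\in W^E}\varepsilon(w)\,\mathbf e(rQ_w(x)).$$

On $r^{-1}\Lambda^*$, the function $\mathbf e(r|x|^2/2)$ is invariant under $W_{\rm aff}$. The function $\Delta$ and the edge factors $\sum_w\varepsilon(w)\mathbf e(\pm r\langle x,wx'\rangle)$ are anti-invariant in each variable. Since $m_v+\deg v$ is even, $F_r$ is invariant under $W_{\rm aff}^V$ on regular lattice points.

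For $a\in C_c^\infty(\mathfrak t^V)$ put
$$Z_r[a]=\sum_{\substack{x\in(r^{-1}\Lambda^*)^V\\ \text{all }x_v\text{ regular}}}a(x)F_r(x).$$
Choose $\chi\in C_c^\infty(\mathfrak t^V)$ whose $W_{\rm aff}^V$-translates sum to 1. Then (2) becomes
$$\tau_r(M_\Gamma)=C\,r^{k/2}\,\mathbf e(c/r)\,Z_r[\chi],\tag{3}$$
with $C$, $c$ and $k\in\mathbb Z$ independent of $r$. The prefactor lies in $\mathcal E_0$.

## 3. Gauss sums with poles

**Lemma 1.** Let $\mathcal C\subset\mathbb R^n$ be a closed convex polyhedral cone with nonempty interior, and let $a\in C_c^\infty(\mathbb R^n)$.

(a) For every real quadratic form $q$, the function $J_a(r)=\int_{\mathcal C}a(t)\mathbf e(rq(t))\,dt$ lies in $\mathcal E$.

(b) If $q$ is semidefinite, then $J_a\in\mathcal E_0$.

(c) If $\ell:\mathbb R^n\to\mathbb R^m$ is linear and $f$ is a Schwartz function, then $\int_{\mathcal C}a(t)f(r\ell(t))\,dt\in\mathcal E_0$.

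*Proof.* Here $r\ge1$ is real. We use induction on $n$, the case $n=0$ being trivial. We also prove that $\deg P_j\le n$ in (a), and that $P_j=0$ for $j>-n$ when $q$ is definite.

Suppose first that the factor depending on $r$ is constant in some direction $u\ne0$. If both $u$ and $-u$ lie in $\mathcal C$, integrate out this direction. Otherwise we may assume $-u\notin\mathcal C$. Put $b(t)=-\int_0^\infty a(t+su)\,ds$, so that $\partial_ub=a$. Some linear form is nonnegative on $\mathcal C$ and positive on $u$, so the support of $b$ meets $\mathcal C$ in a compact set. The divergence theorem now turns the integral into a sum of integrals of the same kind over the facets. In both cases induction applies.

We may therefore assume that $q$ is nondegenerate and $\ell$ is injective. Part (c) then follows by substituting $t=s/r$ and applying Taylor's formula to $a$.

The Euler field $\Theta=\sum t_i\partial_i$ is tangent to the facets, and $\Theta\,\mathbf e(rq)=2r\partial_r\mathbf e(rq)$. The divergence theorem gives $(2r\partial_r+n)J_a=-J_{\Theta a}$. Since $q$ is nondegenerate, $t_i\mathbf e(rq)$ is $r^{-1}$ times a constant-coefficient first derivative of $\mathbf e(rq)$. Integration by parts gives
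$$(2r\partial_r+n)J_a=r^{-1}(J_{a'}+K_a),\tag{4}$$
where $a'\in C_c^\infty$ and $K_a$ is a sum of integrals over facets. By induction $K_a\in\mathcal E$.

Suppose that, for some integer $N$, every $J_a$ is a finite combination of functions $r^{j/2}\log^kr$ plus $O(r^{1/4-N})$. This holds for $N=0$. Multiplying (4) by $r^{n/2-1}$ and integrating gives the same statement for $N+1$. The exponent $1/4$ ensures that the error never integrates to a logarithm. Hence every $J_a$ has a complete expansion.

Integrating (4) term by term shows that the coefficient polynomials satisfy
$$2P_j[J_a]'+(j+n)P_j[J_a]=P_{j+2}[J_{a'}]+P_{j+2}[K_a].$$
We have $P_j[J_a]=0$ for $j>0$, and $\deg P_j[K_a]\le n-1$ for all $j$. Descending induction on $j$ gives $\deg P_j[J_a]\le n-1$ for $j>-n$, and $\deg P_j[J_a]\le n$ for all $j$. This proves (a).

If $q$ is definite, it is definite on each facet, so $P_{j+2}[K_a]=0$ for $j\ge-n$. The recursion then gives $P_j[J_a]=0$ for $j>-n$ and shows that all other $P_j[J_a]$ are constant. This proves (b). ∎

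Now let $Y$ be a Euclidean space, $L\subset Y$ a lattice of full rank, and $p\in Y$. Let $\ell_1,\dots,\ell_k\in L^*$ satisfy $\langle\ell_j,p\rangle\in\mathbb Z$. Repetitions are allowed. Given a homogeneous polynomial $\Omega_0$, put
$$\Omega(\xi)=\frac{\Omega_0(\xi)}{\prod_j\langle\ell_j,\xi\rangle},$$
with $\Omega=0$ where the denominator vanishes. Write $\ell(t)=\sum t_j\ell_j$.

For an integer $n$, the integral $2\pi i\int_0^1(\frac12-t)\mathbf e(-nt)\,dt$ equals $1/n$ if $n\neq0$ and equals $0$ if $n=0$. Therefore the smooth function
$$\widetilde\Omega(\xi)=(2\pi i)^k\,\Omega_0(\xi)\int_{[0,1]^k}\prod_j(\tfrac12-t_j)\ \mathbf e(-\langle\ell(t),\xi\rangle)\,dt$$
equals $\Omega(\xi)$ whenever all $\langle\ell_j,\xi\rangle$ are integers.

Let $\Psi$ be a real polynomial of degree at most 2 on $Y$, with quadratic part $q$. For $a\in C_c^\infty(Y)$ and a positive integer $r$, Poisson summation gives
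$$\sum_{\xi\in L-rp}a(\xi/r)\,\mathbf e(r\Psi(\xi/r))\,\Omega(\xi)=\frac1{\operatorname{vol}(Y/L)}\sum_{\nu\in L^*}\mathbf e(-r\langle\nu,p\rangle)\,J_\nu(r),\tag{5}$$
where
$$J_\nu(r)=\int_Ya(\xi/r)\,\mathbf e\big(r\Psi(\xi/r)-\langle\nu,\xi\rangle\big)\,\widetilde\Omega(\xi)\,d\xi .$$

**Proposition 2.** There are a finite set $\mathcal F\subset L^*$ and a neighbourhood $U$ of $0$ such that the following hold for all $a\in C_c^\infty(U)$.

(a) $\sum_{\nu\notin\mathcal F}|J_\nu(r)|=O(r^{-\infty})$.

(b) $J_\nu\in\mathbf e(r\Psi(0))\,\mathcal E$ for every $\nu$.

(c) Suppose $Y=Y_0\oplus Y_1$ is a $q$-orthogonal splitting such that $q|_{Y_1}$ is nondegenerate, every $\langle\ell_j,\cdot\rangle$ vanishes on $Y_1$, and $q|_{Y_0}$ is definite or zero. Then (b) holds with $\mathcal E_0$ in place of $\mathcal E$.

*Proof.* Substitute $\xi=rz$ and absorb $\Omega_0$ into $a$. Up to a constant and an integer power of $r$, the integral $J_\nu$ becomes
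$$\int_{[0,1]^k}\int_Y a(z)\prod_j(\tfrac12-t_j)\ \mathbf e\big(r[\Psi(z)-\langle\nu+\ell(t),z\rangle]\big)\,dz\,dt .$$
Let $\mathcal F$ consist of those $\nu$ with $\nabla\Psi(0)-\nu\in\ell([0,1]^k)$. If $U$ is small and $\nu\notin\mathcal F$, the $z$-gradient of the phase has length at least $c(1+|\nu|)$. Repeated integration by parts in $z$ proves (a).

For $\nu\in\mathcal F$, use a partition of unity to localize near a point $t_0$ of the cube. If $\nabla\Psi(0)\ne\nu+\ell(t_0)$, the contribution is again $O(r^{-\infty})$, after shrinking $U$ and the neighbourhood of $t_0$. By compactness, $U$ is shrunk only finitely often.

If $\nabla\Psi(0)=\nu+\ell(t_0)$, translate $t_0$ to the origin. The cube then coincides locally with a cone $\mathcal C$, and the contribution is
$$\mathbf e(r\Psi(0))\int_{\mathcal C}\int_Ya(z)\,b(t)\,\mathbf e\big(r[q(z)-\langle\ell(t),z\rangle]\big)\,dz\,dt$$
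with $b\in C_c^\infty$. The phase is a quadratic form on the cone $Y\times\mathcal C$, so Lemma 1(a) proves (b).

For (c), ordinary stationary phase in $Y_1$, with the other variables as parameters, reduces us to $Y=Y_0$. If $q=0$, the integral is $\int_{\mathcal C}b(t)\,\hat a(r\ell(t))\,dt$, and Lemma 1(c) applies.

If $q$ is definite, write the phase as $q(z-z(t))-q(z(t))$ with $z(t)$ linear in $t$. Stationary phase in $z$ gives an asymptotic sum of terms
$$r^{-j-\frac12\dim Y}\int_{\mathcal C}b_j(t)\,\mathbf e(-rq(z(t)))\,dt,\qquad b_j\in C_c^\infty .$$
Lemma 1(b) applies to each of them. ∎

## 4. Two lemmas on flat connections

Fix $p\in\mathfrak t^V$. For each vertex let
$$R_v=\{\alpha\in R:\langle\alpha,p_v\rangle\in\mathbb Z\}.$$
Let $W_v$ be the Weyl group of $R_v$, and let $\Lambda_v\subset\Lambda$ be the group generated by its coroots. Put
$$\Pi_v(\xi)=\prod_{\alpha\in R_v^+}\langle\alpha^\vee,\xi\rangle,\qquad P_v=\{\xi\in\mathfrak t:\langle\xi,\Lambda_v\rangle\subset\mathbb Z\}.$$
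Note that $p_v\in P_v$.

The fixed algebra $\mathfrak g_v$ of $\operatorname{Ad}(\exp p_v)$ has root system $R_v$. Its simply connected group is $\widetilde G_v=K_v\times\mathfrak z_v$, where $K_v$ is compact semisimple and $\mathfrak z_v$ is the centre of $\mathfrak g_v$. The group $P_v$ is the product of the weight lattice of $K_v$ with $\mathfrak z_v$. We give it a Haar measure.

The *slots* of $v$ are $v$ itself and the half-edges at $v$. A family $(y_j)$ in $\mathfrak t$, indexed by the slots of $v$, is *admissible* if
$$\prod_{i=1}^{g_v}[u_i,u_i']\ \prod_j k_j\exp_{\widetilde G_v}(y_j)\,k_j^{-1}=1\tag{6}$$
for some $u_i,u_i',k_j\in\widetilde G_v$. This is a closed condition. It is unaffected by reordering the slots or by changing the signs of all the $y_j$.

Put $A_\xi(y)=\sum_{\sigma\in W_v}\varepsilon(\sigma)\mathbf e(\langle\sigma\xi,y\rangle)$.

**Lemma 3.** The tempered distribution
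$$\mathcal D_v(y)=\int_{\xi\in P_v,\ \Pi_v(\xi)\ne0}\mathbf e(\langle\xi,y_v\rangle)\prod_{h\text{ at }v}A_\xi(y_h)\ \Pi_v(\xi)^{-m_v}\,d\xi$$
is supported on the admissible families.

*Proof.* Integration over $\mathfrak z_v$ gives the delta function of the $\mathfrak z_v$-component of $\sum_jy_j$. This accounts for the $\mathfrak z_v$-component of (6), so it remains to treat $K=K_v$.

Group the regular weights of $K$ into $W_v$-orbits. The product $\Pi_v(\xi)^{-m_v}\prod_hA_\xi(y_h)$ is constant on each orbit, and
$$\sum_\sigma\mathbf e(\langle\sigma\xi,y\rangle)=\Pi_v(\xi)^{-1}\,\Pi_v(\partial_y/2\pi i)\,A_\xi(y).$$
For strictly dominant $\xi$, let $\chi_\xi$ be the character of highest weight $\xi-\rho_K$. By Weyl's character and dimension formulas, our distribution is a constant times the distributional limit
$$\lim_{s\downarrow0}\ \Pi_v(\partial_{y_v})\Big[f_s(y)\prod_jA_{\rho_K}(y_j)\Big],$$
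where
$$f_s(y)=\sum_\xi e^{-s(|\xi|^2-|\rho_K|^2)}\,\frac{\prod_j\chi_\xi(\exp y_j)}{\chi_\xi(1)^{m_v+1}} .$$

By Schur orthogonality, the average of $\chi_\xi$ over the words on the left of (6), as $u_i,u_i',k_j$ range over $K$, is
$$\chi_\xi(1)^{-2g_v-\deg v}\prod_j\chi_\xi(\exp y_j).$$
So $f_s(y)$ is the average over these words of the heat kernel $\sum_\xi e^{-s(|\xi|^2-|\rho_K|^2)}\chi_\xi(1)\chi_\xi$. The heat kernel tends to zero uniformly on compact subsets of $K\setminus\{1\}$. Hence $f_s\to0$ locally uniformly on the set where (6) has no solution. ∎

For $w\in W^E$ and $\nu\in\Lambda^V$, define $y=y(w,\nu)\in\mathfrak t^{V\sqcup H}$ by
$$y_v=b_vp_v-\nu_v,\qquad y_{e^-}=s_ew_e\,p_{e^+},\qquad y_{e^+}=s_ew_e^{-1}p_{e^-}.\tag{7}$$

**Lemma 4.** If $y(w,\nu)$ is admissible at every vertex, then $Q_w(p)-\langle\nu,p\rangle\in CS_G(M_\Gamma)$.

*Proof.* We construct a connection on $X_\Gamma$, compute its Chern–Weil integral, and then deform its boundary value to a flat connection.

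*Construction.* For the slots $j$ of $v$ choose disjoint discs $D_j\subset\Sigma_v$, the $D_h$ being the plumbing discs. Give them polar coordinates $(\varrho_j,\varphi_j)\in[0,1]\times\mathbb R/\mathbb Z$. Let $f$ be a smooth function equal to 0 near 0 and to 1 near 1. Put $\omega_j=f(\varrho_j)\,d\varphi_j$.

Trivialize $X_v$ outside $D_v$, with fibre coordinates $(\varrho,\varphi)$. Since the Euler number is $b_v$, the form $d\varphi$ extends to a connection form $\eta$ on the circle bundle with $d\eta=-b_v\,d\omega_v$.

Define a $T$-connection $\beta_v$ on $\Sigma_v$ as follows. Outside $D_v$ it is any $\mathfrak t$-valued 1-form that equals $y_h\omega_h$ on each $D_h$ and $y_j\,d\varphi_j$ near each $\partial D_j$. On $D_v$ it is $b_vp_v\omega_v$. Along $\partial D_v$ the two forms differ by $\nu_v\,d\varphi_v$, so they are glued by the transition function $\exp(\varphi_v\nu_v)$. By Stokes' theorem the total curvature is $b_vp_v-y_v=\nu_v$.

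On $X_v$ put
$$\mathcal A_v=\beta_v+p_vf(\varrho)\,\eta .$$
Consider an edge $e$ with $e^-$ at $v$ and $e^+$ at $u$. On the plumbing bidisc, the form $f(\varrho)\eta$ of $X_v$ is $s_e\omega_{e^+}$, and that of $X_u$ is $s_e\omega_{e^-}$. By (7),
$$\mathcal A_v=s_e\big((w_ep_u)\,\omega_{e^-}+p_v\,\omega_{e^+}\big)=w_e\mathcal A_u .$$
Gluing by a constant lift of $w_e$ to $G$ therefore gives a $G$-connection $\mathcal A$ on $X_\Gamma$.

*The integral.* On $X_v$ the curvature is $F=d\beta_v+p_v\,d(f\eta)$. The form $d(f\eta)$ has fibre integral 1, and $\int_{X_v}(d(f\eta))^2=\int_{\partial X_v}\eta\wedge d\eta=-b_v$. Thus
$$\tfrac12\int_{X_v}\langle F\wedge F\rangle=\langle\nu_v,p_v\rangle-\tfrac12b_v|p_v|^2 .$$
The same integral over the bidisc of $e$ is $s_e\langle p_v,w_ep_u\rangle$, and each bidisc lies in two of the $X_v$. By inclusion–exclusion,
$$-\tfrac12\int_{X_\Gamma}\langle F\wedge F\rangle=Q_w(p)-\langle\nu,p\rangle .$$

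*Deformation.* The restriction of $\mathcal A$ to $M_\Gamma$ is flat over each $D_v$, since its curvature there is $b_vp_v\,d\omega_v+p_v\,d\eta=0$. The rest of $M_\Gamma$ consists of the pieces $\Sigma_v^\circ\times S^1$, where $\Sigma_v^\circ$ is $\Sigma_v$ with the interiors of all the $D_j$ removed. On such a piece the connection is $\beta_v+p_v\,d\varphi$.

By admissibility, $\Sigma_v^\circ$ carries a flat $\widetilde G_v$-bundle whose connection is $y_j\,d\varphi_j$ in suitable trivializations near the boundary circles. Since $\widetilde G_v$ is connected and simply connected, these trivializations extend over $\Sigma_v^\circ$. We obtain a flat $\mathfrak g_v$-valued 1-form $\beta_v'$ that equals $\beta_v$ near the boundary.

On $\Sigma_v^\circ\times\mathbb R$, gauge away the term $p_v\,d\varphi$. This presents our bundle over $\Sigma_v^\circ\times S^1$ as the mapping torus of the constant element $\exp(\pm p_v)$, with connection form $\beta_v$. That element centralizes $\mathfrak g_v$. So the forms $(1-s)\beta_v+s\beta_v'$, for $0\le s\le1$, define connections on the same bundle, and they are independent of $s$ near the boundary.

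These deformations join $\mathcal A|_{M_\Gamma}$ to a flat connection. The resulting connection on $[0,1]\times M_\Gamma$ is locally pulled back from a 3-manifold, namely from $[0,1]\times\Sigma_v^\circ$ or from $M_\Gamma$. Hence $\langle F\wedge F\rangle=0$ on $[0,1]\times M_\Gamma$, and the Chern–Simons invariant is unchanged. ∎

## 5. Proof of Theorem A

By (3) and a partition of unity, it suffices to prove the following local statement. *Every $p\in\mathfrak t^V$ has a neighbourhood such that*
$$Z_r[a]\in\sum_{\theta\in CS_G(M_\Gamma)}\mathbf e(r\theta)\,\mathcal E$$
*for all $a$ supported in it.* Fix $p$ and use the notation of §4. We shall shrink the neighbourhood finitely many times.

**Step 1: isolate the poles.** Write $x=p+\xi/r$. Near $z=0$, the function $\Delta(p_v+z)$ is $\Pi_v(z)$ times a smooth nonvanishing function. Put $\Omega(\xi)=\prod_v\Pi_v(\xi_v)^{-m_v}$, with value 0 if some $\Pi_v(\xi_v)$ vanishes. This has the form required in §3, because $\Pi_v^{-m_v}=\Pi_v^2/\Pi_v^{m_v+2}$ and $m_v\ge-2$. For some integer $k$,
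$$Z_r[a]=r^k\sum_{\xi\in(\Lambda^*)^V-rp}a_1(\xi/r)\,\Omega(\xi)\sum_w\varepsilon(w)\,\mathbf e\big(rQ_w(p+\xi/r)\big),\tag{8}$$
where $a_1$ is smooth, independent of $r$, and supported near 0.

**Step 2: antisymmetrize at each half-edge.** For $z\in\mathfrak t^{V\sqcup H}$, with an independent coordinate for each slot, put
$$\Phi_w(z)=\tfrac12\sum_vb_v|p_v+z_v|^2+\sum_es_e\big\langle p_{e^-}+z_{e^-},\,w_e(p_{e^+}+z_{e^+})\big\rangle .$$
Let $W_H=\prod_{h\in H}W_{v(h)}$, where $v(h)$ is the vertex of $h$. For $\sigma\in W_H$ define $\iota_\sigma:\mathfrak t^V\to\mathfrak t^{V\sqcup H}$ by
$$(\iota_\sigma\xi)_v=\xi_v,\qquad(\iota_\sigma\xi)_h=\sigma_h\xi_{v(h)} .$$

For $\sigma_h\in W_v$, the map $p_v+z\mapsto p_v+\sigma_hz$ belongs to $W_{\rm aff}$. The edge factors are anti-invariant on lattice points, so the inner sum in (8) equals
$$\frac1{|W_H|}\sum_{w,\sigma}\varepsilon(w)\,\varepsilon(\sigma)\,\mathbf e\big(r\Phi_w(\iota_\sigma\xi/r)\big).$$

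**Step 3: expand.** Apply (5) with $\Psi=\Phi_w\circ\iota_\sigma$, and call the resulting integrals $J_{w,\sigma,\nu}$. Put $\Lambda_p=\prod_v\Lambda_v$ and
$$I_{w,\nu}(r)=\sum_{\sigma\in W_H}\varepsilon(\sigma)\sum_{n\in\Lambda_p}J_{w,\sigma,\nu+n}(r).$$
Since $\langle\Lambda_p,p\rangle\subset\mathbb Z$, we get
$$Z_r[a]=Cr^k\sum_w\varepsilon(w)\sum_{\nu\in\Lambda^V/\Lambda_p}\mathbf e(-r\langle\nu,p\rangle)\,I_{w,\nu}(r).$$

By Proposition 2, up to $O(r^{-\infty})$ only finitely many cosets contribute, and they can be chosen independently of $a$. Since $\Psi(0)=Q_w(p)$, the term indexed by $(w,\nu)$ lies in
$$\mathbf e\big(r[Q_w(p)-\langle\nu,p\rangle]\big)\,\mathcal E .$$
If $y(w,\nu)$ is admissible at every vertex, this phase lies in $CS_G(M_\Gamma)$ by Lemma 4.

**Step 4: the other terms are negligible.** Suppose that $y^0=y(w,\nu)$ is not admissible at some vertex. We show that $I_{w,\nu}=O(r^{-\infty})$.

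Put $\Phi(z)=\Phi_w(z)-\sum_v\langle\nu_v,z_v\rangle$. By (7), $\nabla\Phi(0)=y^0$.

The annihilator of $\Lambda_p$ is $P=\prod_vP_v$, and $\widetilde\Omega=\Omega$ on $P$. For a suitable Haar measure on $P$, Poisson summation over $\Lambda_p$ gives
$$I_{w,\nu}(r)=\sum_\sigma\varepsilon(\sigma)\int_Pa_1(\xi/r)\,\mathbf e\big(r\Phi(\iota_\sigma\xi/r)\big)\,\Omega(\xi)\,d\xi .$$

Multiply $a_1$ by cutoffs in the variables $z_h$ to obtain $a_2\in C_c^\infty(\mathfrak t^{V\sqcup H})$ with $a_2\circ\iota_\sigma=a_1$ for all $\sigma$. The support of $a_2$ can be taken to shrink to $0$ with that of $a_1$. Then $I_{w,\nu}$ is the integral of
$$f_r(\zeta)=a_2(\zeta/r)\,\mathbf e(r\Phi(\zeta/r))$$
against the tempered measure $\sum_\sigma\varepsilon(\sigma)\,\iota_{\sigma*}(\Omega\,d\xi|_P)$. The inverse Fourier transform of this measure is $\mathcal D=\bigotimes_v\mathcal D_v$, which does not depend on $r$. Hence $I_{w,\nu}=\langle\mathcal D,\hat f_r\rangle$, where
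$$\hat f_r(y)=r^{l|V\sqcup H|}\int a_2(z)\,\mathbf e\big(r[\Phi(z)-\langle y,z\rangle]\big)\,dz .$$

By Lemma 3, $\mathcal D$ vanishes on some ball $|y-y^0|<3\delta$. Shrink the supports so that $|\nabla\Phi-y^0|<\delta$ on the support of $a_2$. Integration by parts shows that, on $|y-y^0|\ge2\delta$, each derivative of $\hat f_r$ is $O\big(r^{-N}(1+|y|)^{-N}\big)$ for every $N$. Since $\mathcal D$ is tempered, $I_{w,\nu}=O(r^{-\infty})$. ∎

## 6. Proof of Theorem B

By Theorem A and uniqueness, it suffices to write $\tau_r(M)$ as a finite sum of elements of $\mathbf e(r\theta)\mathcal E_0$ with arbitrary real $\theta$. We apply Proposition 2(a) and (c) directly to (8), with $\Psi(z)=Q_w(p+z)$ and $q=Q_w$.

On a tree, a substitution $x_v\mapsto u_vx_v$ with suitable $u_v\in W$ turns $Q_w$ into $\frac12\sum B_{uv}\langle x_u,x_v\rangle$. We may take $u_v=1$ at any one vertex. If $B$ is definite, then so is $Q_w$, and Proposition 2(c) applies with $Y_1=0$. This proves part 2.

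A Seifert manifold with orientable base has a star-shaped plumbing graph with centre $v_0$. The legs consist of genus zero vertices, and their intersection matrices are nondegenerate.

At a leg vertex $m_v\le0$, so there is no pole. At a lattice point where $x_v$ is not regular, the adjacent edge factors vanish. So, before expanding the sum over $w$, we may drop the regularity condition at the leg vertices and absorb their factors $\Delta^{-m_v}$ into the amplitude. The forms $\ell_j$ then involve only $x_{v_0}$.

Let $Y_1$ be the space of leg variables. The form $Q_w$ is nondegenerate on $Y_1$. On the $Q_w$-orthogonal complement of $Y_1$ it equals $\frac12e_0|x_{v_0}|^2$, where the scalar $e_0$ is the Schur complement of the leg block of $B$, that is, the Seifert Euler number. This form is definite or zero, so Proposition 2(c) applies.

Finally, let the base be non-orientable of even genus, and use (H). The Frobenius–Schur signs disappear and $m_{v_0}+\deg v_0$ is even, so $F_r$ is still invariant. The variable $x_{v_0}$ is now restricted to the fixed space $\mathfrak t'$ of $-w_0$, where $w_0$ is the longest element of $W$.

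The map $-w_0$ preserves $\mathfrak A$ and normalizes $W_{\rm aff}$. Let $W'$ be its centralizer in $W_{\rm aff}$. A regular point of $\mathfrak t'$ is uniquely of the form $\gamma x$ with $\gamma\in W_{\rm aff}$ and $x\in\mathfrak A$. Uniqueness forces $\gamma\in W'$ and $x\in\mathfrak t'$. Regular points are dense in $\mathfrak t'$, because $\rho\in\mathfrak t'$.

Thus $W'$ acts properly and cocompactly on $\mathfrak t'$, and $\mathfrak A\cap\mathfrak t'$ is a fundamental domain for the regular points. We can therefore unfold as in (3), using $(\mathfrak t',\Lambda^*\cap\mathfrak t',W')$ at the central vertex. The argument for orientable bases now applies, with the coroots restricted to $\mathfrak t'$. ∎

## 7. Proof of Theorem C

This section does not use Theorems A and B.

### The Hantzsche–Wendt manifold

For $SU(2)$ the colours are $j=1,\dots,r-1$. All are self-dual, with Frobenius–Schur sign $(-1)^{j-1}$, and
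$$S_{jk}=\sqrt{2/r}\,\sin(\pi jk/r),\qquad \mathsf t_j=\mathbf e\big((j^2-1)/4r\big).$$

In (H) the central weight is 0, and the two legs are single vertices of weights $2$ and $-2$. Their contributions to the exponent of $\kappa_r$ in [HT1, Theorem 3.1] cancel. Hence
$$\tau_r(M_{HW})=\sum_{j=1}^{r-1}(-1)^{j-1}\frac{|U_j|^2}{S_{1j}},\qquad U_j=\sum_{k=1}^{r-1}S_{jk}\,\mathsf t_k^2\,S_{k1}.$$

Let $\gamma(n)=\sum_{k\bmod 2r}\mathbf e\big((k^2+nk)/2r\big)$. Expanding the sines gives
$$U_j=\frac{\mathbf e(-1/2r)}{2r}\big(\gamma(j-1)-\gamma(j+1)\big).$$
The shift $k\mapsto k+r$ shows that $\gamma(n)=0$ when $n+r$ is odd. When $n+r$ is even, reciprocity for Gauss sums gives $\gamma(n)=2\sqrt r\,\mathbf e(\frac18-\frac{n^2}{8r})$. Therefore
$$|U_j|^2=\begin{cases}\dfrac4r\sin^2\dfrac{\pi j}{2r}& j+r\text{ odd},\\[4pt]0& j+r\text{ even}.\end{cases}$$
It follows that
$$\tau_r(M_{HW})=(-1)^r\sqrt{\frac2r}\sum_{\substack{0<j<r\\ j+r\text{ odd}}}\tan\frac{\pi j}{2r}.$$
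Putting $n=r-j$ gives the exact formula in part 1. The estimate follows from $\cot x=1/x+O(1)$ on $(0,\pi/2]$.

### The manifold $M_0$

The plumbing graph has one edge and two vertices, each with $g_v=1$ and $b_v=0$. By (2) and Verlinde's formula,
$$\tau_r(M_0)=D\sum_{\lambda\in I_r}\frac{n_\lambda}{d_\lambda},\qquad n_\lambda=\sum_\mu\frac{S_{\lambda\mu}}{S_{\rho\mu}}=\sum_\mu N_{\lambda\mu}^\mu\ge0,$$
where the $N_{\lambda\mu}^\nu$ are the fusion coefficients. Since $D\asymp r^{\frac12\dim G}$, we must prove
$$c\,r^l\log r\le\sum_\lambda\frac{n_\lambda}{d_\lambda}\le C\,r^l(\log r)^l.\tag{9}$$

Let $V_\lambda$ be the $G$-module of highest weight $\lambda-\rho$, with weight multiplicities $\operatorname{mult}_\lambda$. We use three standard facts about fusion rules (see [DMS, Chapters 13–16]).

* The Kac–Walton formula: $N_{\lambda\mu}^\nu=\sum_{\gamma\in W\ltimes r\Lambda}\varepsilon(\gamma)\operatorname{mult}_\lambda(\gamma\nu-\mu)$.
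* Fusion coefficients are at most the classical tensor product multiplicities. In particular $N_{\lambda\mu}^\nu\le\operatorname{mult}_\lambda(\nu-\mu)$.
* The centre of $G$ acts by isometries of $\overline{\mathfrak A}$, transitively on the points $p$ with $\exp p$ central. The induced action on colours preserves $d_\lambda$ and multiplies the fusion matrix of $\lambda$ by a permutation matrix.

*Lower bound.* Fix a small $\delta>0$. Suppose $|\lambda|\le\delta r$ and $\lambda-\rho$ lies in the root lattice. At least $cr^l$ colours $\mu$ have distance greater than $\delta r$ from the boundary of $r\mathfrak A$. For each of these the Kac–Walton formula gives $N_{\lambda\mu}^\mu=\operatorname{mult}_\lambda(0)$.

The zero weight has the largest multiplicity in $V_\lambda$. Indeed, a nonzero weight $\nu$ in the root lattice is not minuscule, so $\langle\nu,\alpha^\vee\rangle\ge2$ for some root $\alpha$. Then $\nu-\alpha$ is shorter than $\nu$ and has at least the same multiplicity.

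Since $V_\lambda$ has $O(|\lambda|^l)$ distinct weights,
$$\operatorname{mult}_\lambda(0)\ge c|\lambda|^{-l}\dim V_\lambda\ge c|\lambda|^{-l}d_\lambda .$$
So $n_\lambda/d_\lambda\ge c\,r^l|\lambda|^{-l}$. These $\lambda$ are the points of norm at most $\delta r$ of a translated rank $l$ lattice in the open Weyl chamber. Summing over them gives the lower bound in (9).

*Upper bound.* By compactness, it suffices to sum over the $\lambda$ for which $\lambda/r$ lies in a small ball around a given point $p\in\overline{\mathfrak A}$. Define $R_p$, $W_p$ and $\Pi_p$ as in §4.

**Case 1: $R_p=R$.** Then $\exp p$ is central. Move $\lambda$ by the centre to a colour $\lambda'$ with $|\lambda'|\le\delta r$. The facts above give
$$n_\lambda\le Cr^l\max_\nu\operatorname{mult}_{\lambda'}(\nu),\qquad d_\lambda\asymp\prod_{\alpha>0}\langle\lambda',\alpha^\vee\rangle .$$

Filter $V_{\lambda'}$ by Poincaré–Birkhoff–Witt degree. In the associated graded module the lowering operators $f_\alpha$ commute, and $f_\alpha^{\langle\lambda',\alpha^\vee\rangle}$ kills the highest weight vector. In a monomial of given weight, the exponents of the non-simple roots determine those of the simple roots. Hence every weight multiplicity is at most the product of $\langle\lambda',\alpha^\vee\rangle$ over the non-simple positive roots. Therefore
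$$\frac{n_\lambda}{d_\lambda}\le Cr^l\prod_{\alpha\text{ simple}}\langle\lambda',\alpha^\vee\rangle^{-1}.$$
The sum over $\lambda'$ is $O(r^l\log^lr)$.

**Case 2: $R_p\ne R$.** Put $\xi=\lambda-rp$ and $k=|R^+\setminus R_p|$. Then $d_\lambda\asymp r^k|\Pi_p(\xi)|$.

Split the sum defining $S_{\lambda\mu}$ into cosets of $W_p$. For $\sigma\in W_p$ we have $\sigma p-p\in\Lambda$. So each coset contributes a number of modulus one times
$$\sum_{\sigma\in W_p}\varepsilon(\sigma)\,\mathbf e(\langle\sigma\xi,w\mu/r\rangle).$$
The vector $\xi$ is an integral weight for $R_p$. Weyl's character and dimension formulas for $R_p$ therefore give
$$\Big|\frac{S_{\lambda\mu}}{S_{\rho\mu}}\Big|\le C\,|\Pi_p(\xi)|\sum_{w\in W}\ \prod_{\alpha\in R^+\setminus R_p}\big|\sin\pi\langle\alpha,w\mu/r\rangle\big|^{-1}.$$

The span of $R\setminus R_p$ is nonzero and is preserved by every root reflection, so it is all of $\mathfrak t$. Choose $l$ independent roots in $R^+\setminus R_p$. For fixed $w$, the corresponding integers $\langle\alpha^\vee,w\mu\rangle$ determine $\mu$ and are $O(r)$. Hence the product of these $l$ factors, summed over $\mu$, is $O((r\log r)^l)$. Each of the other $k-l$ factors is $O(r)$.

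It follows that $n_\lambda\le C|\Pi_p(\xi)|\,r^k\log^lr$, and so $n_\lambda/d_\lambda=O(\log^lr)$. There are $O(r^l)$ colours, which completes the proof of (9).

### No Puiseux expansion exists

In both examples, for some real $d$ and all large $r$,
$$c\,r^d\log r\le|\tau_r|\le C\,r^d(\log r)^l .$$
An expansion of the form (1) would give $\tau_r=r^\alpha f(r)+o(r^\alpha)$, where $f(r)=\sum c_\theta\mathbf e(r\theta)$ is bounded and does not tend to zero. The lower bound forces $\alpha>d$, and the upper bound forces $\alpha\le d$. This is a contradiction. ∎

## References

[A1] J. E. Andersen, The asymptotic expansion conjecture, in *Problems on invariants of knots and 3-manifolds* (T. Ohtsuki, ed.), Geom. Topol. Monogr. 4; arXiv:math/0406190.

[A2] J. E. Andersen, The Witten–Reshetikhin–Turaev invariants of finite order mapping tori I, J. reine angew. Math. 681 (2013).

[AHLMSS] J. E. Andersen, L. Han, Y. Li, W. E. Mistegård, D. Sauzin, S. Sun, A proof of Witten's asymptotic expansion conjecture for WRT invariants of Seifert fibered homology spheres, arXiv:2510.10678.

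[AJ] J. E. Andersen, S. F. Jørgensen, On the Witten–Reshetikhin–Turaev invariants of torus bundles, arXiv:1206.2552.

[AP] J. E. Andersen, W. E. Petersen, Asymptotic expansions of the Witten–Reshetikhin–Turaev invariants of mapping tori I, arXiv:1803.09510.

[Au] D. Auckly, Topological methods to compute Chern–Simons invariants, Math. Proc. Cambridge Philos. Soc. 115 (1994).

[BK] B. Bakalov, A. Kirillov Jr., *Lectures on Tensor Categories and Modular Functors*, AMS, 2001.

[C] L. Charles, On the Witten asymptotic conjecture for Seifert manifolds, arXiv:1605.04124.

[CM] L. Charles, J. Marché, Knot state asymptotics I, II, Publ. Math. IHÉS 121 (2015).

[DMS] P. Di Francesco, P. Mathieu, D. Sénéchal, *Conformal Field Theory*, Springer, 1997.

[GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.

[H1] S. K. Hansen, Reshetikhin–Turaev invariants of Seifert 3-manifolds and a rational surgery formula, Algebr. Geom. Topol. 1 (2001).

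[H2] S. K. Hansen, Analytic asymptotic expansions of the Reshetikhin–Turaev invariants of Seifert 3-manifolds for SU(2), arXiv:math/0510549.

[HT1] S. K. Hansen, T. Takata, Quantum invariants of Seifert 3-manifolds and their asymptotic expansions, Geom. Topol. Monogr. 4 (2002), 69–87.

[HT2] S. K. Hansen, T. Takata, Reshetikhin–Turaev invariants of Seifert 3-manifolds for classical simple Lie algebras, and their asymptotic expansions, arXiv:math/0209403.

[J] L. C. Jeffrey, Chern–Simons–Witten invariants of lens spaces and torus bundles, and the semiclassical approximation, Comm. Math. Phys. 147 (1992).

[KK] P. Kirk, E. Klassen, Chern–Simons invariants of 3-manifolds decomposed along tori and the circle bundle over the representation space of $T^2$, Comm. Math. Phys. 153 (1993).

[L] K. Liu, Heat kernel and moduli space, Math. Res. Lett. 3 (1996).

[M] Y. Murakami, A framework for proving quantum modularity: application to Witten's asymptotic expansion conjecture, arXiv:2508.21710.

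[N] W. D. Neumann, A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves, Trans. Amer. Math. Soc. 268 (1981).

[R] L. Rozansky, Residue formulas for the large $k$ asymptotics of Witten's invariants of Seifert manifolds. The case of SU(2), arXiv:hep-th/9412075.

[T] V. G. Turaev, *Quantum Invariants of Knots and 3-Manifolds*, de Gruyter, 1994.

[W] E. Witten, On quantum gauge theories in two dimensions, Comm. Math. Phys. 141 (1991).
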